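\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\lra{\longrightarrow}
\def\CP{\mathbb{C}\mathrm{P}}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\B{\mathrm{Bar}}
\DeclareMathOperator{\HAQ}{HAQ}
\DeclareMathOperator{\Hom}{Hom}

\title[Retracts and cores of $MU$]
{Retracts and cores of \boldmath$MU$ as an $E_n$ ring spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Basterra and Mandell showed that $BP$ splits off $p$-local complex
cobordism as an $E_4$ ring spectrum. We solve the splitting problem
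for every $n$ and every prime~$p$. For $n\geq3$ there is a unique
smallest $E_n$ retract of $MU$. Its homotopy ring has a polynomial
generator in degree $i(2p-2)$ exactly when $i$ can be written in base
$p$ with digits between $1$ and $\min\{p,(n-1)/2\}$. We classify all
$E_n$ retracts of the Adams summand of $MU$. We also compute the
result of Priddy's cellular construction in $E_n$ ring spectra for
even $n$ with $4\leq n\leq2p+2$, where it is a core of $MU$, and in
commutative $S$-algebras, where it is not.
\end{abstract}

\maketitle

\section*{Introduction}

The Brown--Peterson spectrum can be extracted from $p$-local complex
cobordism in two ways. It is the smallest unital retract of $MU$, split
off by Quillen~\cite{Quillen}. It is also the result of killing the odd
homotopy groups of the sphere as economically as possible, by
Priddy~\cite{Priddy}, and so it is a \emph{core} of $MU$ in the sense
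of Hu, Kriz and May~\cite{HKM}. Our goal is to determine what these two
procedures produce when they must respect an $E_n$ multiplication. The
starting point is the work of Baker, Gilmour and Reinhard~\cite{BGR},
who use topological Andr\'e-Quillen homology to carry the theory
of~\cite{BakerMay} over to commutative $S$-algebras, and who ask for
cores of $MU$ at odd primes.

Basterra and Mandell~\cite{BM13} proved that $BP$ is an $E_4$ retract
of $MU$, and Chadwick and Mandell~\cite{CM} analysed $E_2$ and $E_4$
maps out of $MU$. The latter analysis depends on the fact that $B^nBU$
has even cohomology for $n=2,4$, which fails for larger~$n$. In the
other direction, there is no $E_\infty$ map $BP\lra MU$~\cite{HKM}, and
Lawson and Senger~\cite{Lawson,Senger} showed that there is no
$E_{2p+3}$ map $MU\lra BP$. Lee~\cite{Lee} has recently given $BP$ the
structure of an $E_{\max\{5,2p-3\}}$ $MU$-algebra. These results leave
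open which retracts exist for $n\geq5$.

We show that the answer is governed by base $p$ digits. There is a
chain of retracts
\[
BP=M_1,\ M_2,\ \ldots,\ M_p
\]
of $MU$, where $\pi_*M_J$ has a polynomial generator in degree
$i(2p-2)$ for each $i$ that can be written with digits $1,\ldots,J$.
For $J<p$, the smallest $E_n$ retract of $MU$ is $M_J$ when $n=2J+1$
or $2J+2$. For $2p+1\leq n\leq\infty$ it is $M_p$, the Thom spectrum
over the Adams summand of $BU$ (Theorem~\ref{thm:smallest}). In fact we
classify all $E_n$ retracts of $M_p$ (Theorem~\ref{thm:classification}).
For $n=2J+2$ with $1\leq J\leq p$, Priddy's construction gives a core
of $MU$, and its generators are indexed by the same expansions with the
first digit required to be~$1$ (Theorem~\ref{thm:core}). For $n=\infty$
they are indexed by admissible sequences (Theorem~\ref{thm:Einfty}).

The digit $j$ comes from the $p$-th power map in the $2j$-fold bar
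construction. For $MU$ these bar constructions generally contain
torsion, and the main step, in Section~\ref{sec:congruences}, is to
transfer the action of an $E_n$ endomorphism to certain torsion free
spaces by localising at heights $1$ and~$2$. The principle of recovering
complex cobordism of such spaces from Morava $K$-theory is that of
Ravenel, Wilson and Yagita~\cite{RWY}. The use of Thom spectra over
Wilson spaces in Section~\ref{sec:cores} follows Hahn and
Yuan~\cite{HY} and Hahn, Raksit and Wilson~\cite{HRW}.

We fix a prime $p$ and put $q=2p-2$. Spectra and infinite loop spaces
are $p$-local, and homology has $\Z_{(p)}$ coefficients unless others
are shown. A spectrum is \emph{even} if its odd homotopy groups vanish.
An \emph{$E_n$ retract} of $A'$ is an $E_n$ ring spectrum $A$ admitting
$E_n$ maps $A\lra A'\lra A$ whose composite is an equivalence. We write
$Q$ and $P$ for indecomposables and primitives, and $\mathcal{P}^k$ for
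the reduced power, meaning $\mathrm{Sq}^{2k}$ when $p=2$.

\section{Recollections on Thom spectra and bar constructions}
\label{sec:recollections}

We will often use the following observation. A graded ring retract of a
connected polynomial $\Z_{(p)}$-algebra of finite type is polynomial.
Indeed, its indecomposables form a direct summand, so lifts of a basis
are part of a set of polynomial generators for the larger ring.

Let $\ell$ be the Adams summand of $ku$ and put
$\ell_m=\Omega^\infty\Sigma^m\ell$. The identity component of $\ell_0$
is $W=\ell_q$, a factor of the infinite loop space $BU$. Thus
$B^mW=\ell_{m+q}$, and there are fibration sequences
\begin{equation}\label{eqn:fibration}
K(\Z_{(p)},m-1)\lra B^mW\xrightarrow{\ v\ }\ell_m.
\end{equation}
There is also an infinite loop splitting
$BSU\simeq\ell_4\times\ell_6\times\cdots\times\ell_{2p}$. The homology
and cohomology of $BSU$ are polynomial~\cite{Adams}. Hence, for
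$2\leq j\leq p$, both $H_*(\ell_{2j})$ and $H^*(\ell_{2j})$ are
polynomial, with one generator in each degree $2j+iq$, $i\geq0$.

Let $M$ be the Thom spectrum of $W\lra BU$, a commutative $S$-algebra.
We call it the \emph{Adams summand} of $MU$. At $p=2$ it is $MU$ itself.

\begin{proposition}\label{prop:M}
$M$ is an $E_\infty$ retract of $MU$.
\end{proposition}
\begin{proof}
Let $p$ be odd and let $\gamma\colon bu\lra bgl_1S$ be the
$J$-homomorphism. The stable Adams conjecture, due to Friedlander and
proved in $p$-local form in~\cite{BK}, says that
$\gamma\circ\psi^r\simeq\gamma$ as maps of spectra for every prime
$r\neq p$. Choose $r$ to be a primitive root mod~$p$, and write
$bu=\Sigma^q\ell\vee C$. The homotopy of $C$ lies in even degrees not
divisible by $q$, where $\psi^r-1$ is invertible. So we may include $C$
in $bu$ by means of $\psi^r-1$ and still have a complement to
$\Sigma^q\ell$. On this complement $\gamma$ is null. Therefore $\gamma$
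factors through a retraction $bu\lra\Sigma^q\ell$, and we pass to Thom
spectra.
\end{proof}

It follows that
\[
\pi_*M=\Z_{(p)}[x_1,x_2,\ldots],\qquad
H_*(M)\cong H_*(W)=\Z_{(p)}[b_1,b_2,\ldots],\qquad |x_i|=|b_i|=iq.
\]
We take $b_i$ to be the image of the standard generator of
$H_{iq}(\CP^\infty)$ under $\CP^\infty\lra BU\lra W$. By the theorem of
Milnor and Novikov, the Hurewicz homomorphism
$Q\pi_{iq}M\lra QH_{iq}(M)$ is bijective unless $i=1+p+\cdots+p^{s-1}$
for some $s$. In that case it is injective with image of index $p$, and
we may take $x_i=v_s$.

\begin{definition}
The $i$-th \emph{multiplier} of a ring map $f\colon M\lra M$ is the
scalar $\lambda_i(f)\in\Z_{(p)}$ by which $f$ acts on $QH_{iq}(M)$, or
equivalently on $Q\pi_{iq}M$. We put $\lambda_0(f)=1$.
\end{definition}

For a commutative $S$-algebra $R$ we write $R[Y]=R\wedge Y_+$. If $R$
is a commutative $M$-algebra, the Thom diagonal gives an equivalence of
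commutative $R$-algebras $R\wedge M\simeq R[W]$. It also associates to
an $n$-fold loop map $g\colon W\lra SL_1M$ the $E_n$ map
\[
f_g\colon M\lra M\wedge W_+\xrightarrow{\ 1\wedge g\ }M\wedge M\lra M.
\]
By~\cite[section~3]{CM}, every $E_n$ endomorphism of $M$ is homotopic to
one of this form. The maps $g$ form the $\Z_{(p)}$-module
$[B^nW,B^nSL_1M]$. Working modulo decomposables, we find
\begin{equation}\label{eqn:mu}
\lambda_i(f_g)=1+\mu_i(g),\quad\text{where}\quad
g_*(b_i)=\mu_i(g)\,b_i\in QH_{iq}(M),
\end{equation}
and each $\mu_i$ is additive in $g$.

We need the following standard properties of the iterated bar
construction; see~\cite{BM11} and~\cite[section~5.2.3]{Lurie}. Let $A$
be an augmented $E_n$ $R$-algebra and let $1\leq m\leq n$. Then $\B^mA$
is naturally an $E_m$ coalgebra, and for $m<n$ it is also naturally an
algebra. There are natural suspension maps $\sigma$ from the suspension
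of the reduced part of $\B^{m-1}A$ to $\B^mA$. For a connected infinite
loop space $Y$ we have
\[
\B^mR[Y]\simeq R[B^mY],
\]
and these structures are induced by the diagonal, the loop product and
the map $\Sigma B^{m-1}Y\lra B^mY$. In particular $\sigma$ annihilates
decomposables in homology.

\section{Congruences for $E_n$ endomorphisms}\label{sec:congruences}

This section is devoted to the proof of the following result.

\begin{theorem}\label{thm:congruence}
Let $1\leq j\leq p$ and let $f\colon M\lra M$ be an $E_{2j+1}$ map. Then
\[
\lambda_{pi+j}(f)\equiv\lambda_i(f)\pmod p\qquad(i\geq0).
\]
\end{theorem}

Fix $j$ and $f$, and write $\lambda_i=\lambda_i(f)$. The map $f$
preserves the Thom class $U$, and $\mathcal{P}^1U$ spans $H^q(M;\F_p)$,
so
\begin{equation}\label{eqn:lambda1}
\lambda_1\equiv1\pmod p.
\end{equation}

Let $R$ be the $p$-completion of $M$, so that
$R_*=\Z_p[x_1,x_2,\ldots]$. Then $f$ induces an $E_{2j+1}$ $R$-algebra
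endomorphism $f_R$ of $R[W]$. This need not preserve the augmentation
$\varepsilon$, so we modify it. For a commutative $R$-algebra $A$, the
homotopy classes of $E_{2j+1}$ $R$-algebra maps $R[W]\lra A$ form the
abelian group $[B^{2j+1}W,B^{2j+1}GL_1A]$, naturally in $A$. Using this
group structure and the unit $\eta\colon R\lra R[W]$, put
\[
\bar f=f_R-\eta\varepsilon f_R.
\]
Then $\varepsilon\bar f$ is the zero element, namely $\varepsilon$, so
$\bar f$ may be regarded as a map of augmented algebras. The correction
disappears after base change to $H\Z_p$, because $GL_1H\Z_p$ is
discrete. Hence, on lifting each $b_k$ to $\widetilde{R}_{kq}(W)$, we
have
\begin{equation}\label{eqn:triangular}
\bar f_*(b_k)\equiv\lambda_kb_k+\sum_{1\leq l<k}a_{kl}b_l
\qquad(a_{kl}\in R_*)
\end{equation}
modulo the square of the augmentation ideal. For $m\leq2j+1$ let
$f^{(m)}=\B^m\bar f$, an endomorphism of $R[B^mW]$.

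\begin{proof}[Proof of Theorem~\ref{thm:congruence} for $j=1$]
The case $i=0$ is~\eqref{eqn:lambda1}, so let $i\geq1$. The map
$f^{(2)}$ induces a Hopf algebra endomorphism of
$H_*(B^2W;\Z_p)=H_*(\ell_{2p};\Z_p)$. The indecomposables in degree
$2+iq$ are free of rank one and $\sigma^2b_i$ is non-zero there, as is
seen rationally. So the endomorphism acts on them by $\lambda_i$.
Dually it acts by $\lambda_i$ on the one-dimensional space
$PH^{2+iq}(\ell_{2p};\F_p)$. The $p$-th power of a generator of this
space is a non-zero primitive of degree $p(2+iq)=2+(pi+1)q$. Therefore
$\lambda_{pi+1}\equiv\lambda_i^p\equiv\lambda_i$.
\end{proof}

For larger $j$ this argument is not enough: $B^{2j}W$ has no class
corresponding to $i=0$, and its homology has torsion when $j>2$. We
will instead make $f$ act on the primitives of $\ell_{2j}$. For this
we use the commutative $R$-algebras
\[
R_1=L_{K(1)}R,\qquad R_2=L_{K(2)}R,\qquad R_{12}=L_{K(1)}L_{K(2)}R.
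\]

\begin{lemma}\label{lem:intersection}
The map $R_*\lra\pi_*R_1$ is injective, and remains so modulo $p$. Two
elements of $\pi_*R_1$ and $\pi_*R_2$ with the same image in
$\pi_*R_{12}$ come from a unique element of $R_*$.
\end{lemma}
\begin{proof}
The $K(h)$-localisation of an $MU$-module is obtained by inverting
$v_h$ and completing at $(p,\ldots,v_{h-1})$; see~\cite{GM,Hovey}. So
all four homotopy rings are torsion free and degreewise $p$-complete.
Put $\Lambda=\F_p[x_i:i\geq2]$, which contains $v_2=x_{p+1}$. Modulo
$p$, the homotopy rings of $R,R_1,R_2,R_{12}$ are the graded rings
\[
\Lambda[v_1],\qquad\Lambda[v_1^{\pm1}],\qquad
\Lambda[v_2^{-1}][[v_1]],\qquad\Lambda[v_2^{-1}]((v_1)).
\]
The first is the intersection of the second and third inside the
fourth. This proves the assertions modulo $p$, and they follow
integrally by successive approximation.
\end{proof}

For the rest of the section let $2\leq j\leq p$, and put
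\[
Y=\ell_{2j},\qquad Y'=B^{2j}W.
\]
By Ravenel and Wilson~\cite{RW}, $K(\Z,m)$ is $K(h)$-acyclic for
$m\geq h+2$. Since $2j\geq4$, the fibrations~\eqref{eqn:fibration} give
isomorphisms
\begin{equation}\label{eqn:isos}
v^*\colon R_1^*(Y)\xrightarrow{\cong}R_1^*(Y'),\qquad
v^*\colon A^*(BY)\xrightarrow{\cong}A^*(BY')\quad(A=R_1,R_2,R_{12}).
\end{equation}
Through the first of these, the coalgebra map $f^{(2j)}$ defines a ring
endomorphism $\alpha$ of $R_1^*(Y)$.

The ring $R_*(Y)$ is polynomial over $R_*$, so
$A^*(Y)=\Hom_{R_*}(R_*(Y),A_*)$ for every $R$-module~$A$. In particular
$R^*(Y)\subseteq R_1^*(Y)$. Let
\[
\Pi=\Hom_{R_*}(QR_*(Y),R_*)\subseteq R^*(Y)
\]
be the module of primitives.

\begin{proposition}\label{prop:descent}
The endomorphism $\alpha$ preserves $\Pi$.
\end{proposition}
\begin{proof}
The bar spectral sequence shows that $R_*(BY)$ is a free $R_*$-module
and that $\sigma\colon QR_*(Y)\lra\widetilde{R}_{*+1}(BY)$ is a split
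monomorphism. So any $s\in\Pi$ is the cohomology suspension $\sigma^*t$
of a class $t\in\widetilde{R}^*(BY)$. Consider
\[
t'=(f^{(2j+1)})^*v^*t\in\widetilde{R}^*(BY').
\]
For $A=R_1,R_2,R_{12}$, by~\eqref{eqn:isos} there is a unique
$t_A\in\widetilde{A}^*(BY)$ for which $v^*t_A$ is the image of $t'$. By
uniqueness, $t_{R_1}$ and $t_{R_2}$ both map to $t_{R_{12}}$. The
suspensions $\sigma^*t_A$ are therefore compatible homomorphisms
$QR_*(Y)\lra A_*$. By Lemma~\ref{lem:intersection} they come from a
single $s'\in\Pi$. In $R_1^*(Y')$ we have
\[
v^*s'=\sigma^*t'=(f^{(2j)})^*v^*s,
\]
which says that $\alpha(s)=s'$.
\end{proof}

Let $\rho\colon R^*(Y)\lra H^*(Y;\Z_p)$ be the ring map induced by
$R\lra H\Z_p$. It carries $\Pi^{2j+kq}$ onto
$PH^{2j+kq}(Y;\Z_p)\cong\Z_p$, and a generator of this group is
non-zero modulo $p$.

\begin{lemma}\label{lem:leading}
If $k\geq0$ and $s\in\Pi^{2j+kq}$, then
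$\rho(\alpha s)\equiv\lambda_k\rho(s)\pmod p$.
\end{lemma}
\begin{proof}
For $l\geq1$ put $y_l=v_*\sigma^{2j}b_l\in R_{2j+lq}(Y)$. Suppose that
$k\geq1$. For $l<k$ the value $\langle s,y_l\rangle$ lies in a negative
homotopy group of $R$, so it vanishes. Hence~\eqref{eqn:triangular}
gives
\[
\langle\alpha s,y_k\rangle=\lambda_k\langle s,y_k\rangle\in\pi_0R=\Z_p.
\]
These pairings can be computed in ordinary homology. There $y_k$ spans
the rational indecomposables of degree $2j+kq$, because $v$ is an
isomorphism on homotopy in that degree. So
$\rho(\alpha s)=\lambda_k\rho(s)$.

Now let $k=0$. A class $s\in\Pi^{2j}$ is a map
$Y\lra\Omega^\infty\Sigma^{2j}R$, and $\rho(s)=a\iota$, where $\iota$
is the fundamental class and $a\in\Z_p$ is the degree of this map on
$\pi_{2j}$. The next non-zero homotopy group of either space is
$\pi_{2j+q}$. Since $M\lra MU\lra BP\lra\ell$ is an isomorphism on
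homotopy up to degree $q$, both first $k$-invariants are unit multiples
of $\beta\mathcal{P}^1\iota$. This class has order exactly $p$, because
$2j\geq4$. By naturality of $k$-invariants, the degree of $s$ on
$\pi_{2j+q}$ is congruent modulo $p$ to $a$ times a fixed unit. The
class $y_1$ is the Hurewicz image of a generator of $\pi_{2j+q}Y$, since
$b_1$ is the bottom class of $W$. Thus
\[
\langle s,y_1\rangle\equiv a\,u\,v_1\pmod p,
\]
where $u$ is a unit independent of $s$. By~\eqref{eqn:triangular},
$\langle\alpha s,y_1\rangle=\lambda_1\langle s,y_1\rangle$. Applying the
congruence to both $s$ and $\alpha s$, and using~\eqref{eqn:lambda1}, we
get $\rho(\alpha s)\equiv\lambda_1\rho(s)\equiv\rho(s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:congruence} for $j\geq2$]
Choose $s\in\Pi^{2j+iq}$ with $\rho(s)$ a generator. The class $s^p$ is
primitive modulo $p$, and it has degree $2j+(pi+j)q$. As $QR_*(Y)$ is
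free, there is a $t\in\Pi$ with $s^p\equiv t$ modulo $pR^*(Y)$. Since
$\alpha$ is a ring map,
\[
(\alpha s)^p\equiv\alpha t\pmod{pR_1^*(Y)}.
\]
Both sides lie in $R^*(Y)$ by Proposition~\ref{prop:descent}, so by
Lemma~\ref{lem:intersection} they are congruent modulo $pR^*(Y)$. Now
apply $\rho$ and Lemma~\ref{lem:leading} to obtain
\[
\lambda_i^p\,\rho(s)^p=\lambda_{pi+j}\,\rho(s)^p\in H^*(Y;\F_p).
\]
This ring is polynomial, so $\rho(s)^p\neq0$ and the result follows.
\end{proof}

\section{The $E_n$ retracts of $MU$}\label{sec:retracts}

Every integer $i\geq1$ has a unique expansion
\[
i=d_1p^{r-1}+\cdots+d_{r-1}p+d_r,\qquad d_1,\ldots,d_r\in\{1,\ldots,p\}.
\]
By the \emph{digits} of $i$ we always mean these numbers, with $d_1$
first and $d_r$ last. For $1\leq j\leq p$, passing from $i$ to $pi+j$
appends the digit $j$.

\begin{definition}
Let $1\leq J\leq p$. An integer $i\geq1$ is \emph{$J$-free} if its last
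digit exceeds $J$. A set $D$ of positive integers is \emph{$J$-closed}
if it contains $1,\ldots,J$ and if
\[
pi+j\in D\iff i\in D\qquad(i\geq1,\ 1\leq j\leq J).
\]
\end{definition}

A $J$-closed set is determined by its $J$-free elements, and these may
be chosen arbitrarily. The smallest $J$-closed set is
\[
D_J=\{i\geq1:\text{all digits of $i$ are at most $J$}\}.
\]
For $J=p$ it consists of all positive integers.

We first use Chern classes to construct endomorphisms, in the manner
of~\cite{CM}. Let $J<p$ and put
\[
\kappa_i=(k+1)(k+2)\cdots(k+J),\quad\text{where }k=i(p-1).
\]
Since $k\equiv-i\pmod p$, the number $\kappa_i$ is a unit exactly when
$i$ is $J$-free.

\begin{lemma}\label{lem:chern}
Let $J<p$, and suppose that some digit of $i$ differs from $1$. There is
a $(2J+2)$-fold loop map $g_i\colon W\lra SL_1M$ which lifts to the
$(iq-1)$-connected cover and satisfies $\mu_i(g_i)=\kappa_i$. In
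particular $\mu_l(g_i)=0$ for $l<i$.
\end{lemma}
\begin{proof}
Put $d=J+1$ and $k=i(p-1)$. We may normalise $x_i$ so that its Hurewicz
image is $b_i$ modulo decomposables. The cohomology of $BU$ and the
homotopy of $M$ are even, so the class
$c_{k+d}\cdot x_i\in H^{2k+2d}(BU;\pi_{2k}M)$ lifts to a map
\[
BU\lra B^{2d}\tau_{\geq2k}SL_1M.
\]
Compose this with the map $w\colon B^{2d}W\lra B^{2d}BU\lra BU$ given by
Bott periodicity, and loop $2d$ times to obtain $g_i$. Then
$\mu_i(g_i)=\langle c_{k+d},w_*\sigma^{2d}b_i\rangle$.

Modulo decomposables, $b_i$ maps to the class in $H_{2k}(BU)$ coming
from $\CP^\infty$. So this number is a Chern number of the $d$-fold
Bott suspension of $L-1$ on $\Sigma^{2d}\CP^\infty$, where $L$ is the
canonical line bundle. On a suspension we have
$c_m=(-1)^{m-1}(m-1)!\,\mathrm{ch}_m$. The number is therefore
$\pm(k+d-1)!/k!=\pm\kappa_i$, and we adjust the sign.
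\end{proof}

Infinite linear combinations $\sum a_ig_i$ with $a_i\in\Z_{(p)}$ make
sense, since the wedge of the spectra $\tau_{\geq iq}sl_1M$ is also
their product. Only the terms with $i\leq l$ contribute to $\mu_l$.

\begin{proposition}\label{prop:em}
Let $J<p$ and let $D$ be $J$-closed, with characteristic function
$\chi$. For each $m\geq0$ there is an $E_{2J+2}$ endomorphism $e_m$ of
$M$ such that $\lambda_i(e_m)\equiv\chi(i)\pmod p$ for all $i\geq1$, and
$\lambda_i(e_m)=0$ whenever $1\leq i\leq m$ and $i\notin D$.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:congruence}, the congruences hold for all $i$ as
soon as they hold for the $J$-free~$i$. For $m=0$ take $f_g$ with
$g=\sum a_ig_i$, summed over $J$-free $i$. By~\eqref{eqn:mu} and
Lemma~\ref{lem:chern}, the $a_i$ can be chosen in turn so that
$\lambda_i(f_g)=\chi(i)$ for these $i$.

Suppose that $e_{m-1}$ has been constructed. If $m\in D$, put
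$e_m=e_{m-1}$. Otherwise $p$ divides $\lambda_m(e_{m-1})$, and some
digit of $m$ differs from $1$ because $D_1\subseteq D$. Multipliers are
multiplicative under composition, so some iterate $f_g$ of $e_{m-1}$
has $\lambda_m(f_g)\in\kappa_m\Z_{(p)}$. Add a multiple of $g_m$ to $g$
to make this multiplier zero. Then add multiples of the $g_i$ for
$J$-free $i>m$, in turn, to make $\lambda_i=\chi(i)$. These additions do
not affect the multipliers below $m$, and we obtain~$e_m$.
\end{proof}

The first paragraph of this proof applies to any function $\chi$ with
$\chi(0)=1$ that satisfies the congruences of
Theorem~\ref{thm:congruence} for $j\leq J$. So these congruences are
the only restrictions on the multipliers modulo~$p$.

If $A$ is a ring retract of $M$ then $\pi_*A$ is polynomial. Let $D(A)$
be the set of $i$ for which it has a generator in degree $iq$.

\begin{theorem}\label{thm:classification}
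Let $3\leq n\leq\infty$ and $J=\min\{p,\lfloor(n-1)/2\rfloor\}$. Then
$A\mapsto D(A)$ is a bijection from equivalence classes of $E_n$
retracts of $M$ to $J$-closed sets. Moreover $A$ is an $E_n$ retract of
$A'$ if and only if $D(A)\subseteq D(A')$.
\end{theorem}
\begin{proof}
A retract $A$ gives a homotopy idempotent $E_n$ endomorphism of $M$
whose multipliers form the characteristic function of $D(A)$. So $D(A)$
is $J$-closed by Theorem~\ref{thm:congruence}. If $D(A)\subseteq D(A')$,
the composite
\[
A\lra M\lra A'\lra M\lra A
\]
is bijective on $Q\pi_*A$ and hence is an equivalence. If the two sets
are equal, then $A\lra A'$ is an equivalence for the same reason. The
converse implication is clear.

It remains to realise a $J$-closed set $D$. For $J=p$ we take $M$, so
assume $J<p$. Using Proposition~\ref{prop:em}, form the $E_{2J+2}$ ring
spectra
\[
A=\operatorname{holim}\bigl(\cdots\xrightarrow{e_3}M\xrightarrow{e_2}M
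\xrightarrow{e_1}M\bigr),\qquad
A''=\operatorname{hocolim}\bigl(M\xrightarrow{e_1}M\xrightarrow{e_2}M
\xrightarrow{e_3}\cdots\bigr).
\]
We will show that $A\lra M\lra A''$ is an equivalence and that $D(A)=D$.

Put $\Gamma=\pi_*M$ and $\Gamma_D=\Z_{(p)}[x_i:i\in D]$. Call a graded
ring endomorphism of $\Gamma$ \emph{$m$-good} if its multipliers are
units for $i\in D$ and vanish for $i\leq m$, $i\notin D$. Such an
endomorphism is injective on $\Gamma_D$. We claim that a composite $u$
of at least $m$ endomorphisms which are $m$-good satisfies
\begin{equation}\label{eqn:image}
u(\Gamma)=u(\Gamma_D)\quad\text{in degrees at most $mq$}.
\end{equation}
This is clear for $m=0$. For $m>0$ write $u=u'u_1$, where $u_1$ is the
first map applied. By induction, $u'(\Gamma)$ is generated in degrees
below $mq$ by the $u'(x_i)$ with $i\in D$. For these $i$, the element
$u(x_i)$ is a unit multiple of $u'(x_i)$ plus $u'$ of a decomposable.
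Induction on degree now shows that $u'(\Gamma)\subseteq u(\Gamma_D)$ in
degrees below $mq$. If $i\leq m$ and $i\notin D$, then $u_1(x_i)$ is
decomposable, so $u(x_i)\in u(\Gamma_D)$. This proves~\eqref{eqn:image}.

Fix $m$ and work in degrees at most $mq$. At any stage of the inverse
tower beyond the $m$-th, the images of the sufficiently late stages are
nested subrings. By~\eqref{eqn:image}, each is polynomial on classes
that reduce to a basis of $Q\Gamma_D$. So they coincide, and the
transition maps between these stable images are isomorphisms. It follows
that $\lim^1$ vanishes, that $\pi_*A$ is polynomial, and that
$Q\pi_*A\lra Q\Gamma$ is an isomorphism onto $Q\Gamma_D$.

Indecomposables commute with sequential colimits, so $Q\Gamma_D$ maps
isomorphically onto $Q\pi_*A''$. Hence $\pi_*A\lra\pi_*A''$ is
surjective. It is injective because the generators of $\pi_*A$ map to
part of a set of polynomial generators at each finite stage of the
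colimit.
\end{proof}

Let $M_J$ be the retract corresponding to $D_J$. It is an $E_{2J+2}$
ring spectrum, and $M_p=M$ is $E_\infty$. Its homotopy ring is
\[
\pi_*M_J\cong\Z_{(p)}[x_i:\text{all digits of $i$ lie in
$\{1,\ldots,J\}$}].
\]

\begin{theorem}\label{thm:smallest}
Let $3\leq n\leq\infty$ and $J=\min\{p,\lfloor(n-1)/2\rfloor\}$. Then
$M_J$ is an $E_n$ retract of $MU$, and each of its $E_n$ endomorphisms
is an equivalence. If $A$ is any $E_n$ ring spectrum admitting $E_n$
maps $MU\lra A\lra MU$, then $M_J$ is an $E_n$ retract of $A$. In
particular, $M_J$ is the unique smallest $E_n$ retract of $MU$.
\end{theorem}
\begin{proof}
It is a retract by Proposition~\ref{prop:M} and
Theorem~\ref{thm:classification}. An $E_n$ endomorphism $h$ of $M_J$
gives an endomorphism $M\lra M_J\xrightarrow{h}M_J\lra M$. By
Theorem~\ref{thm:congruence} its multipliers at the elements of $D_J$
are congruent to $\lambda_0=1$. So $h$ is bijective on indecomposables
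and is an equivalence. Apply this to the composite
$M_J\lra MU\lra A\lra MU\lra M_J$.
\end{proof}

\begin{corollary}\label{cor:threshold}
For $3\leq n\leq2p$, the Adams summand $M$ has continuum many
inequivalent $E_n$ retracts. For $n\geq2p+1$, every $E_n$ endomorphism
of $M$ is an equivalence.
\end{corollary}

\section{Nuclear $E_n$ ring spectra and cores of $MU$}\label{sec:cores}

In this section $n\geq4$ is even or infinite. For a connective $E_n$
ring spectrum $A$ with $\pi_0A=\Z_{(p)}$, the algebra
$H\Z_{(p)}\wedge A$ is augmented. We write $\HAQ_*(A)$ for the reduced
homotopy of its $n$-fold bar construction, shifted down by $n$. When
$n=\infty$ we take the colimit along $\sigma$, which is the group
$\HAQ_*(A,S)$ of~\cite{BGR}. Suspension gives a map
\[
\sigma^n\colon QH_*(A)\lra\HAQ_*(A),
\]
and its composite with the usual Hurewicz homomorphism is the $\HAQ$
Hurewicz homomorphism. Attaching $E_n$ cells of dimension $m\geq2$ gives
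a pair whose relative homotopy vanishes below degree $m$ and is free on
the cells in degree $m$. This group maps isomorphically onto the
relative $\HAQ$, which is concentrated in that degree.
See~\cite[section~2]{BGR} and~\cite{BM05,BM11}.

Priddy's construction now reads as follows. Start with $X^{[0]}=S$. Form
$X^{[2k]}$ from $X^{[2k-2]}$ by attaching $E_n$ cells of dimension $2k$
along a minimal set of generators of $\pi_{2k-1}X^{[2k-2]}$. The colimit
$X=X_n$ is even and of finite type, and it is nuclear in the sense
of~\cite{HKM}. The next result uses the arguments of~\cite{Priddy}
and~\cite[section~3]{BGR}.

\begin{proposition}\label{prop:nuclear}
The $E_n$ ring spectrum $X$ maps to every even $E_n$ ring spectrum. Its
Hurewicz homomorphism $\pi_*X\lra\HAQ_*(X;\F_p)$ is zero in positive
degrees. Every $E_n$ endomorphism of $X$ is an equivalence, and so is
every $E_n$ map $A\lra X$ that is injective on homotopy. Thus $X$ is
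minimal atomic.
\end{proposition}
\begin{proof}
The obstructions to extending a map over the cells lie in odd homotopy
groups of the target. Let $C_{2k}$ be the free $\Z_{(p)}$-module on the
$2k$-cells, so that $\HAQ_{2k}(X)=C_{2k}$. In the exact sequence
\[
\pi_{2k}X^{[2k]}\lra C_{2k}\xrightarrow{\ \partial\ }
\pi_{2k-1}X^{[2k-2]}\lra0,
\]
the map $\partial$ is bijective modulo $p$. So the image of the first
map lies in $pC_{2k}$.

An endomorphism of $X$ may be taken to be cellular. If it is an
equivalence on $X^{[2k-2]}$, then it is bijective on $C_{2k}/p$ and so
on $C_{2k}$. Hence it is an equivalence on $X^{[2k]}$, and by induction
on $X$. Finally, if $A\lra X$ is injective on homotopy then $A$ is
even. There is then a map $X\lra A$, and $X\lra A\lra X$ is an
equivalence, so $A\lra X$ is also surjective on homotopy.
\end{proof}

To compute $\pi_*X$, put $Z=\Omega^\infty\Sigma^qBP$. Let $T$ be the
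Thom spectrum of the infinite loop map $Z\lra W\lra BU$ induced by
$BP\lra\ell$. Wilson~\cite{Wilson} proved that $H_*(B^{2j}Z)$ and
$H^*(B^{2j}Z)$ are polynomial on even generators for all $j\geq0$. Two
applications of the bar spectral sequence show that
\begin{equation}\label{eqn:double}
\sigma^2\colon QH_*(B^{2j}Z;\F_p)\lra PH_{*+2}(B^{2j+2}Z;\F_p)
\end{equation}
is injective. It is bijective, since both sides have the dimension of
the corresponding rational homotopy group.

\begin{lemma}\label{lem:T}
$X$ is an $E_n$ retract of $T$. The rings $\pi_*X$ and $H_*(X)$ are
polynomial, each with $r(i)$ generators in degree $iq$ and no others,
where $r(1)=1$. For $i>1$ the map
$\sigma^n\colon QH_{iq}(X;\F_p)\lra\HAQ_{iq}(X;\F_p)$ is zero.
\end{lemma}
\begin{proof}
The fibre of $Z\lra W$ has even homotopy and $W$ has free homology in
even degrees, so there is a section. This gives a unital map of spectra
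$MU\lra M\lra T$. Hence $T$ is a retract of the even spectrum
$MU\wedge T$, and there is an $E_n$ map $X\lra T$.

The obstructions to lifting an $E_n$ map from $T$ up the Postnikov tower
of $X$ lie in $H^{m+n+1}(B^nZ;\pi_mX)$, or in
$H^{m+1}(\Sigma^qBP;\pi_mX)$ when $n=\infty$;
see~\cite{BM13,CM} and~\cite{Basterra,BM05}. These groups vanish by
evenness, so there is an $E_n$ map $T\lra X$. By
Proposition~\ref{prop:nuclear}, $X$ is a retract of $T$. In particular
$H_*(X)$ is polynomial on generators in degrees divisible by~$q$.

Being even, $X$ admits a map of ring spectra from $BP$, and
$BP\lra X\lra T\lra BP$ is an equivalence. The ring
$BP_*(X)=\pi_*X[t_1,t_2,\ldots]$ is polynomial, so its retract $\pi_*X$
is polynomial too. Therefore
\[
\pi_*X=BP_*[y_\alpha],\qquad H_*(X;\F_p)=H_*(BP;\F_p)[y_\alpha]
\]
for suitable classes $y_\alpha$. This compares the numbers of
generators, and $r(1)=1$ since $H_q(T)$ has rank one.

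The $y_\alpha$ are spherical, so $\sigma^n$ annihilates them modulo $p$.
Let $z_1$ generate $H_q(T;\F_p)$, and use Dyer--Lashof operations to
define $z_{s+1}=Q^{p^s}z_s$, or $Q^{2^{s+1}}z_s$ if $p=2$. By
Steinberger's calculation~\cite[chapter~III]{BMMS}, the $z_s$ map to
polynomial generators of $H_*(BP;\F_p)$ inside the dual Steenrod
algebra. So their images in $QH_*(X;\F_p)$ span it together with the
$y_\alpha$. In $H_*(T;\F_p)\cong H_*(Z;\F_p)$ the operations commute with
suspension, and instability gives $\sigma^3z_{s+1}=0$. This proves the
last assertion.
\end{proof}

Following~\cite{HKM}, a \emph{core} of an $E_n$ ring spectrum $A$ is a
nuclear $E_n$ ring spectrum together with an $E_n$ map to $A$ that is
injective on homotopy.

\begin{theorem}\label{thm:core}
Let $1\leq J\leq p$ and $n=2J+2$. Then $\pi_*X_n$ is polynomial, with
one generator in degree $iq$ for each $i$ whose first digit is $1$ and
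whose digits are all at most $J$. There is an $E_n$ map $X_n\lra MU$
which is a core.
\end{theorem}
\begin{proof}
Put $H_j=\pi_*\B^{2j}(H\F_p\wedge X)$. For $1\leq j\leq J$ this is a
Hopf algebra retract of $H_*(B^{2j}Z;\F_p)$, and the retraction is
defined over $\Z_{(p)}$. So $H_j$ is polynomial, and a rational count
shows that it has $r(i)$ generators in degree $2j+iq$ for $i\geq1$ and
no others. Passing to retracts in~\eqref{eqn:double}, we can factor
$\sigma^n$ as
\[
QH_0\cong PH_1\lra QH_1\cong PH_2\lra\cdots\lra QH_J
\hookrightarrow H_{J+1}.
\]

By Milnor and Moore~\cite[section~4]{MM}, the kernel of $PH_j\lra QH_j$
consists of the primitive $p$-th powers. As $H_j$ is polynomial, these
correspond bijectively to the primitives of which they are the $p$-th
powers. So in degree $2j+iq$ the kernel has dimension $r(i')$ if
$i=pi'+j$ with $i'\geq1$. In all other degrees the map is injective,
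hence bijective. For a given $i$ at most one $j\in\{1,\ldots,J\}$
contributes, since $J\leq p$. But $\sigma^n$ vanishes for $i>1$ by
Lemma~\ref{lem:T}. Therefore, for $i>1$,
\[
r(i)=
\begin{cases}
r(i')&\text{if $i=pi'+j$ with $i'\geq1$ and $1\leq j\leq J$},\\
0&\text{otherwise}.
\end{cases}
\]
Together with $r(1)=1$, this gives the stated generators.

We construct an $E_n$ map $X\lra M$ one skeleton at a time. Suppose that
$\pi_*X$ has a generator $y$ in degree $iq$. Its image $\bar y\in C_{iq}$
is non-zero, because $\sigma^n$ is rationally injective on the
indecomposables of $H_*(T)$. An extension over the $iq$-cells can be
altered by any cochain $c\colon C_{iq}\lra\pi_{iq}M$, and this changes
the image of $y$ by $c(\bar y)$. So we can arrange that $y$ maps to a
non-zero element of $Q\pi_{iq}M$. The generators then map to part of a
set of polynomial generators of $\pi_*M\otimes\mathbb{Q}$. Hence
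$X\lra M\lra MU$ is injective on homotopy.
\end{proof}

For commutative $S$-algebras the digits are replaced by Steenrod
operations. Recall that $(i_1,\ldots,i_s)$ is \emph{admissible} if
$i_t\geq p\,i_{t+1}$ for $1\leq t<s$.

\begin{theorem}\label{thm:Einfty}
The minimal atomic commutative $S$-algebra $X_\infty$ has polynomial
homotopy, with one generator in degree $q(1+i_1+\cdots+i_s)$ for each
admissible sequence $(i_1,\ldots,i_s)$ that is empty or has $i_s\geq p$.
No ring map $X_\infty\lra MU$ is injective on homotopy.
\end{theorem}
\begin{proof}
The dual of $\HAQ_*(T;\F_p)$ is $H^*(\Sigma^qBP;\F_p)$. It has a basis
of admissible monomials $\mathcal{P}^I\iota$ in the reduced powers,
applied to the bottom class. By Lemma~\ref{lem:T} there is a homotopy
idempotent $E_\infty$ endomorphism $e$ of $T$ for which the image $V$ of
$e^*$ is dual to $\HAQ_*(X;\F_p)$, and $\iota\in V$. The module
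$\HAQ_*(X)$ is free, and it agrees rationally with $Q\pi_*X$. So it
suffices to find a basis of~$V$.

Say that an application of $\mathcal{P}^k$ to a class $c$ is
\emph{large} if $2k>|c|$. We claim that $e^*$ commutes with large
operations. For $N$ sufficiently big, regard $c$ as a class of degree
$|c|+N$ on $B^NZ$. There $\mathcal{P}^k$ is the power operation of lower
index $(|c|+N-2k)(p-1)$ on the cochains. Since $|c|+N-2k\leq N-2$, it
depends only on their $E_N$ structure, and this is preserved by
$\B^Ne$. So $V$ contains the span $V'$ of all classes obtained from
$\iota$ by sequences of large operations.

Conversely, let $c\in V$ have degree greater than $q$. By
Lemma~\ref{lem:T} it restricts to zero in $H^*(Z;\F_p)$. Admissible
monomials whose outermost operation is large restrict to zero by
instability. The remaining ones are linearly independent there, as one
sees by applying them to the product of the Euler classes on
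$(\CP^\infty)^{p-1}$. So $c=\sum\mathcal{P}^kc_k$ with each operation
large. Then $c=e^*c=\sum\mathcal{P}^ke^*c_k$, and induction on degree
gives $V=V'$.

Suppose that $|c|=2m$ and that both operations in
$\mathcal{P}^a\mathcal{P}^bc$ are large, so $b>m$ and $a>m+(p-1)b$. If
$a<pb$, the Adem relation expresses this class in terms of the classes
$\mathcal{P}^{a+b-t}\mathcal{P}^tc$ with $pt\leq a$, and the coefficients
are $\pm\binom{(p-1)(b-t)-1}{a-pt}$. A non-zero coefficient requires
$t>a-(p-1)b>m$, and then $a+b-t>pt>m+(p-1)t$. So both new operations are
large, and $V'$ is spanned by the admissible monomials in which every
operation is large. If $b>m$ and $a\geq pb$, then $a>m+(p-1)b$. Thus a
non-empty admissible monomial has this property exactly when its
innermost operation is large, that is, when $i_s\geq p$.

The sequences of length two already give at least a constant times $d^2$
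generators of degree at most $d$, for large $d$. The ring $\pi_*MU$ has
at most $d/2$ generators in that range, so it does not contain that many
algebraically independent elements there.
\end{proof}

\section{Some examples}\label{sec:examples}

\noindent
\textbf{The Brown--Peterson spectrum:}
The set $D_1$ consists of the numbers $1+p+\cdots+p^{s-1}$, so
$M_1\lra MU\lra BP$ is an equivalence. For $n=4$,
Theorem~\ref{thm:smallest} therefore recovers the splitting of Basterra
and Mandell, and Theorem~\ref{thm:core} gives $X_4\simeq BP$. Every
unital retract of $MU$ has $BP$ as a summand, so nothing smaller occurs
for $n\leq2$. The smallest retract $M_J$ and the core $X_{2J+2}$ agree
only when $J=1$.

\bigskip
\noindent
\textbf{The prime $2$:}
Here $M_2=MU$, so $MU$ has no proper $E_5$ retract. It does have the
proper $E_6$ core $X_6$, with generators in degrees $2i$ for
\[
i=1;\quad3,4;\quad7,\ldots,10;\quad15,\ldots,22;\quad\ldots.
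\]
This should be compared with the $E_\infty$ core of~\cite{HKM}
and~\cite[section~5]{BGR}, the Thom spectrum over $Sp/U$, whose
generators correspond to the odd values of $i$.

\bigskip
\noindent
\textbf{The prime $3$:}
The smallest $E_5$ or $E_6$ retract is $M_2$, with generators in degrees
$4i$ for
\[
i=1,2;\quad4,5,7,8;\quad13,14,16,17,22,23,25,26;\quad\ldots.
\]
These are the integers with no zero in their usual ternary expansion.
For example, the generator of degree $12$ can be split off by an $E_6$
idempotent but not by an $E_7$ idempotent. The $E_6$ core $X_6$ has
generators for
\[
i=1;\quad4,5;\quad13,14,16,17;\quad\ldots,
\]
while the $E_8$ core $X_8$ has generators for
$i=1;\ 4,5,6;\ 13,\ldots,21;\ \ldots$.

\bigskip
\noindent
\textbf{Growth:}
There are $J^r$ elements of $D_J$ with $r$ digits. So for $2\leq J\leq p$
the number of generators of $\pi_*M_J$ in degrees at most $d$ has order
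$d^{\log J/\log p}$. These exponents interpolate between the logarithmic
growth of $BP$ and the linear growth of $MU$.

\section*{Concluding remarks}

The smallest $E_n$ retract of $MU$ is now known for all $n$ and $p$, but
our results on cores are less complete. We have not computed $\pi_*X_n$
for finite $n>2p+2$, where several suspensions can have kernels in the
same degree. Nor have we identified an $E_\infty$ core of $MU$ at an odd
prime, which is the form in which the question is posed in~\cite{BGR}.
Theorem~\ref{thm:Einfty} does show that such a core must have cells of
odd dimension: a core with only even cells would map to and from
$X_\infty$, and so would contain it as a retract.

Our arguments concern retracts, and an $E_n$ structure on $M_J$ need not
come from a splitting of $MU$. In particular they do not determine the
largest $n$ for which $BP$ is an $E_n$ ring spectrum. The same question
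can now be asked for each of $M_2,\ldots,M_{p-1}$.

\end{document}
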